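\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{MainThm}{Theorem}
\newtheorem{MainCor}[MainThm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\dd}{\partial}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\colim}{colim}

\title{Unit cotangent bundles with fixed boundary and\\ contact mapping class groups of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
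\maketitle

\begin{abstract}
\noindent We determine which finitely generated groups occur as groups of contact mapping classes of a sphere of dimension at least $7$: they are exactly the recursively presented groups. For each $n\geq4$, one Stein fillable contact structure on $S^{2n-1}$ realises all of them, by formally trivial contactomorphisms. On $S^5$ we obtain a non-abelian free group. The contactomorphisms come from one-strand braids in a manifold with boundary, whose unit cotangent bundle we embed in the sphere. Although the sphere is simply connected, the symplectic homology of its filling still remembers the braid.
\end{abstract}

The smooth mapping class group of an odd-dimensional sphere is finite. In dimension $3$ the same is true of the contact mapping class group $\pi_0\Cont(S^3,\xi)$, for every contact structure $\xi$ \cite{Eli92,Vog18}. In higher dimensions much less is known about which groups can occur. Even for cyclic groups, Gironella \cite[Remark 3]{Gir18} asked for contactomorphisms which have infinite order up to contact isotopy but are formally trivial, so that algebraic topology cannot detect them. Fern\'andez and Mu\~noz-Ech\'aniz \cite{FM22} found such examples on connected sums of $3$-manifolds.

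In this paper we answer Gironella's question on spheres of every odd dimension at least $5$. From dimension $7$ on, we solve the general problem for spheres, by determining all the finitely generated groups which occur.

Our use of braids is suggested by work of Dattin \cite{Dat22}. He treats the unit cotangent bundle of a manifold with boundary as a sutured contact manifold, and lifts a braid to it by the conormal construction. His Floer complexes are generated by geodesics, indexed by homotopy classes, and the braid can be read from them because the boundary is not allowed to move. We use braids to construct contactomorphisms. A braid with one strand gives a contactomorphism of such a unit cotangent bundle, fixed near the boundary, and we place this bundle inside a contact sphere. If the resulting contactomorphism of the sphere were trivial, we would get a symplectomorphism of the filling which is fixed at infinity. It would then preserve the homotopy classes of short geodesics, and this forces the braid to be trivial.

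\subsection*{Cotangent setting}

\paragraph{Cotangent extensions.} Let $M$ be a closed manifold and $V\subset M$ a compact subset. Loosely speaking, a \emph{cotangent extension} of $(M,V)$ is a Liouville domain $X$ obtained by enlarging the disc bundle $D^*M$ over $V$ only. Its boundary still contains the unit cotangent bundle of $M\setminus V$. Hence every diffeomorphism $f$ with compact support in $M\setminus V$ induces a contactomorphism $c_f$ of $\dd X$.

\paragraph{Braids.} Suppose that $M$ is a connected sum. Dragging one summand along a loop in the rest of the manifold, away from $V$, gives such a diffeomorphism. We choose $V$ large enough for handles attached over it to turn $S^*M$ into a sphere, and small enough for the loops in its complement to realise a prescribed group.

\subsection*{Main results}

\subsubsection*{Groups of contact mapping classes}

Spheres carry their standard smooth structure. We write $\mathcal T(Y,\xi)\subset\pi_0\Cont(Y,\xi)$ for the subgroup of formally trivial classes. These classes are in particular smoothly trivial.

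\begin{MainThm}\label{M.universal}
For every $n\geq4$ there is a Stein fillable contact structure $\xi$ on $S^{2n-1}$ such that every finitely presented group embeds in $\mathcal T(S^{2n-1},\xi)$.
\end{MainThm}

\begin{MainThm}\label{M.five}
There is a Stein fillable contact structure $\xi$ on $S^5$ such that $\mathcal T(S^5,\xi)$ contains a free group of rank two.
\end{MainThm}

In both theorems, no non-trivial element of the subgroups we construct is even symplectically pseudo-isotopic to the identity. Both also hold with the sphere replaced by any closed connected manifold of the same dimension which admits a Stein fillable contact structure, and likewise with ``Liouville'' in place of ``Stein''. The contact structures on spheres that we use are not the standard ones, and we do not know whether Theorem \ref{M.universal} holds on $S^5$.

Theorem \ref{M.universal} is sharp. Recall that a finitely generated group is \emph{recursively presented} if some algorithm lists the words which represent the identity.

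\begin{MainThm}\label{M.classification}
Let $n\geq4$. A finitely generated group embeds in $\pi_0\Cont(S^{2n-1},\xi)$ for some contact structure $\xi$ if and only if it is recursively presented.
\end{MainThm}

\begin{MainCor}\label{M.cor}
Let $\xi$ be the contact structure constructed for Theorem \ref{M.universal}.
\begin{enumerate}
\item The group $\pi_0\Cont(S^{2n-1},\xi)$ contains every finite group and is not residually finite.
\item There are finitely many contactomorphisms of $(S^{2n-1},\xi)$ such that no algorithm decides whether a word in them is contact isotopic to the identity.
\item Contact Nielsen realisation fails: some finite subgroup of $\pi_0\Cont(S^{2n-1},\xi)$ does not lift to $\Cont(S^{2n-1},\xi)$.
\item The fundamental group at $\xi$ of the space of contact structures on $S^{2n-1}$ contains every finitely presented group.
\end{enumerate}
\end{MainCor}

\subsubsection*{Rigidity with fixed boundary}

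The only input from holomorphic curves is the following statement. It puts no restriction on what is attached over $V$. For a free homotopy class of loops $\alpha$, we write $\alpha^k$ for its $k$-fold iterate.

\begin{MainThm}\label{M.rigidity}
Let $X$ be a cotangent extension of $(M,V)$, with $\dim M\geq3$, and let $f\in\Diff_c(M\setminus V)$. Assume that $c_f$ is symplectically pseudo-isotopic to the identity. Then for every free homotopy class $\alpha$ of $M$ with a representative in $M\setminus V$, there is $k\in\ZZ$ such that $f_*\alpha=\alpha^k$.
\end{MainThm}

\subsection*{Relation to other works}

\paragraph{Contact mapping classes.} Smoothly trivial contactomorphisms which are not contact isotopic to the identity were found in higher dimensions by Bourgeois \cite{Bou06}, and by Massot and Niederkr\"uger \cite{MN16}, who also obstruct pseudo-isotopies. Gironella's examples \cite{Gir18} have infinite order, but are not formally trivial. Lanzat and Zapolsky \cite{LZ18} embed braid groups in the contact mapping class groups of certain open contact manifolds. None of these manifolds is closed and simply connected.

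\paragraph{Large groups on simply connected manifolds.} Seidel \cite{Sei08} and McLean \cite{McL11} hide a fundamental group in the Floer theory of a simply connected manifold by attaching handles to a cotangent bundle. The closest construction to ours is that of Alves and Meiwes \cite{AM19}, who use homology spheres, plumbings and subcritical handles to build contact spheres on which every Reeb flow has positive entropy. Our spheres are built on the same pattern. The additional point is that the handles must avoid a whole family of braids, so that the group acts and its relations hold. In dimension $7$ this uses finger moves and Clifford tori, as in Casson's work on $4$-manifolds.

\paragraph{Sutured manifolds.} The sutured framework is due to Colin, Ghiggini, Honda and Hutchings \cite{CGHH11}. From \cite{Dat22} we take the use of braids, but no theorem. Our main tool is Viterbo's restriction map, together with the action filtration. Filtered Floer homology was used to study non-contractible orbits in cotangent bundles in \cite{BPS03,Web06}. Our Lemma \ref{lem.short} is an elementary substitute for the covariant functoriality of \cite{GPS20}.

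\subsection*{Organisation}

Section \ref{sec.prelim} collects definitions and standard facts. In Section \ref{sec.spheres} we introduce cotangent extensions and construct the contact spheres. Section \ref{sec.floer} compares the symplectic homologies of two domains with the same short Reeb orbits, and Section \ref{sec.rigidity} deduces Theorem \ref{M.rigidity}. In Section \ref{sec.groups} we apply it to braids and prove the remaining results.

\tableofcontents

\section{Contact mapping classes and Liouville domains}\label{sec.prelim}

Contact structures are cooriented, and contactomorphisms preserve the coorientation. Singular homology has integer coefficients unless stated otherwise.

\subsection{Formal contactomorphisms}

Following \cite{Gir18}, a \emph{formal contactomorphism} of $(Y,\xi)$ is a pair $(f,F_t)$. Here $f$ is a diffeomorphism, and $(F_t)_{t\in[0,1]}$ is a path of bundle automorphisms of $TY$ covering $f$, such that $F_0=df$ and $F_1$ preserves $\xi$ with its coorientation and conformal symplectic structure. These pairs form a group under composition. A contactomorphism $c$ is \emph{formally trivial} if $(c,dc)$ lies in the identity component.

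\begin{lem}\label{lem.formal}
Let $D\subset Y$ be a smooth closed ball. The group of components of the group of formal contactomorphisms supported in $D$ is solvable.
\end{lem}

\begin{proof}
Let $m=\dim Y$. The group maps to $\pi_0\Diff(D\text{ rel }\dd D)$, which is abelian. By homotopy lifting, the kernel is represented by pairs $(\mathrm{id},F_t)$. Trivialise the structure over $D$, and let $G\subset GL_m(\mathbb R)$ be the structure group. Then $F_1$ defines an element of the abelian group $\pi_m(G)$. If this element vanishes, we can deform the pair so that $F_1=\mathrm{id}$, and such pairs are classified by the abelian group $\pi_{m+1}(GL_m(\mathbb R))$.
\end{proof}

\subsection{Liouville domains and pseudo-isotopies}

Let $(X,\lambda)$ be a Liouville domain, $\hat X$ its completion and $\Phi^t$ the Liouville flow. The complement of the skeleton in $\hat X$ is the symplectisation of $\dd X$. The \emph{radial function} $\rho_X$ equals $e^t$ on $\Phi^t(\dd X)$ and $0$ on the skeleton. A \emph{period} of $\dd X$ is the period of a closed Reeb orbit of $\lambda|_{\dd X}$. The periods form a closed, nowhere dense set which is bounded away from $0$.

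A \emph{Liouville subdomain} is a compact submanifold $U\subset\hat X$ of codimension $0$ such that $(U,\lambda)$ is a Liouville domain. The flow identifies $\hat U$ with an open subset of $\hat X$, and we set $\rho_U=\infty$ outside it. If $U\subset X$, then $\rho_X\leq\rho_U$.

A contactomorphism $c$ lifts to an automorphism $\tilde c$ of the symplectisation preserving $\lambda$. It is \emph{(symplectically) pseudo-isotopic to the identity} if some symplectomorphism of the symplectisation equals the identity near the negative end and $\tilde c$ near the positive end. A contactomorphism which is contact isotopic to the identity has this property: lift the isotopy and cut off its Hamiltonian near the negative end.

Conversely, a diffeomorphism $\phi$ of $\hat X$ with $\phi^*\lambda=\lambda$ commutes with $\Phi^t$ and preserves the skeleton. Away from the skeleton it is the lift of a contactomorphism of $\dd X$.

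\begin{lem}\label{lem.compact}
Let $\phi^*\lambda=\lambda$, and assume that the induced contactomorphism is pseudo-isotopic to the identity. Then there is an exact symplectomorphism $\psi$ of $\hat X$, with compact support in $\Int X$, which equals $\phi$ near the skeleton.
\end{lem}

\begin{proof}
Let $\Theta$ be a pseudo-isotopy, extended by the identity over the skeleton. The closed form $\Theta^*\lambda-\lambda$ vanishes near the skeleton, so it is exact. Hence $\Theta^{-1}\phi$ is exact, has compact support, and equals $\phi$ near the skeleton. Take $\psi=\Phi^{-T}\Theta^{-1}\phi\,\Phi^T$ with $T$ large. It still equals $\phi$ near the skeleton, because $\phi$ commutes with the flow.
\end{proof}

\subsection{Weinstein handles}

We refer to \cite[Chapter 6]{Gei08} and \cite{CE12}. Consider an isotropic sphere $S^{k-1}\subset\dd X$ with a trivialisation of its conformal symplectic normal bundle. Attaching a Weinstein $k$-handle along it gives a Liouville domain containing $X$ as a subdomain. The boundary is unchanged outside an arbitrarily small neighbourhood of the sphere. If $X$ is Weinstein then so is the new domain, and the boundary of a Weinstein domain is Stein fillable.

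When $k=2$ and $\dim X\geq6$, changing the trivialisation by a loop of unitary matrices changes the obstruction to extending a trivialisation of $\det_\CC TX$ over the handle by the degree of that loop. So if $c_1(X)=0$, we can attach the handle in such a way that $c_1$ remains zero.

\begin{lem}\label{lem.isotropic}
Let $(O,\xi)$ be a contact manifold of dimension at least $5$, possibly open, with $c_1(\xi)=0$. Let $k\in\{1,2\}$. Any finite collection of maps $S^k\to O$ is homotopic to a collection of disjoint isotropic embeddings with trivial conformal symplectic normal bundles.
\end{lem}

\begin{proof}
Complex bundles over $S^k$ are classified by their rank and $c_1$. So $TS^k\otimes\CC$ embeds in the pull-back of $\xi$, with trivial complement. Gromov's $h$-principle for isotropic immersions \cite{EM02} gives isotropic immersions with these formal data. Since $2k<\dim O$, generic isotropic immersions are disjoint embeddings.
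\end{proof}

Finally, attaching an $n$-handle along the boundary of a cotangent fibre of a Lagrangian $L^n$ amounts to plumbing with $D^*S^n$. It creates a Lagrangian sphere meeting $L$ transversely in one point, and the operation can be iterated along any tree.

\section{Cotangent extensions and contact spheres}\label{sec.spheres}

\subsection{Cotangent extensions}\label{ssec.extension}

Let $M$ be a closed connected manifold of dimension $n\geq3$, let $V\subset M$ be compact, and set $C=M\setminus V$.

\begin{dfn}
A \emph{cotangent extension} of $(M,V)$ is a Liouville domain $X$ which contains the unit disc bundle $(D^*_gM,p\,dq)$ of some metric $g$ as a Liouville subdomain, in such a way that $S^*_gM|_C\subset\dd X$.
\end{dfn}

In this situation $T^*M$ is an open subset of $\hat X$, the zero section lies in the skeleton, and $\rho_X=|p|_g$ on $T^*C$. In particular $T^*M|_N$ is closed in $\hat X$ for every compact $N\subset C$. This has two consequences.

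\paragraph{Lifting diffeomorphisms.} For $f\in\Diff_c(C)$, the cotangent lift $f^\sharp$ extends by the identity to a diffeomorphism $\phi_f$ of $\hat X$ preserving $\lambda$. We denote the induced contactomorphism of $\dd X$ by $c_f$. It is supported in $S^*_gM|_C$, and we obtain a homomorphism $\pi_0\Diff_c(C)\to\pi_0\Cont(\dd X)$.

\paragraph{Changing the metric.} Let $g'$ be a metric equal to $g$ outside a compact set $N\subset C$. Replacing $\rho_X$ by $|p|_{g'}$ on $T^*C$ defines a new cotangent extension $X'\subset\hat X$, which contains $D^*_{g'}M$. It has the same completion as $X$, and $\dd X'$ coincides with $\dd X$ outside $T^*M|_N$.

\subsection{Blocks}

We write $\Fr(C)$ for the oriented frame bundle of an oriented manifold $C$. For a connected space $V$, we write $H_2(H_1(V))$ for the second homology of the group $H_1(V)$. The abelianisation of $\pi_1(V)$ induces a map $H_2(V)\to H_2(H_1(V))$.

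\begin{dfn}
A \emph{block} $(P,V,A)$ consists of a closed connected oriented $n$-manifold $P$, a compact connected submanifold $V\subset P$ of codimension $0$ with non-empty connected complement $C$, and a non-trivial subgroup $A\subset\pi_1(P)$, such that:
\begin{itemize}
\item[(B1)] $H_1(P)=0$, $H_2(P)$ is free, and $H_k(P)=0$ for $3\leq k\leq n-1$;
\item[(B2)] the maps $\pi_1(V)\to\pi_1(P)$ and $H_2(V)\to H_2(P)$ are onto;
\item[(B3)] the kernel of $H_2(V)\to H_2(P)$ maps onto $H_2(H_1(V))$;
\item[(B4)] the inclusion $A\subset\pi_1(P)$ lifts to a homomorphism $A\to\pi_1(\Fr(C))$.
\end{itemize}
\end{dfn}

The first three conditions allow us to kill the topology of $P$ from within $V$. The last one leaves room for braids in $C$.

\begin{prop}\label{prop.blocks}
There is a $3$-dimensional block with $A\cong\ZZ$. If $n\geq4$ and $A$ is a non-trivial finitely presented group with $H_1(A)=H_2(A)=0$, there is an $n$-dimensional block with group $A$.
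\end{prop}

\begin{proof}
\emph{Dimension $3$.} Let $P$ be the Brieskorn homology sphere $\Sigma(2,3,7)$. Let $V$ be the exterior of a knot representing an element of infinite order, and let $A$ be generated by this element. Then $H_2(P)=0$, $H_1(V)=\ZZ$ and $H_2(\ZZ)=0$. The group $\pi_1(V)$ surjects onto $\pi_1(P)$ by general position, and $C$ is parallelisable. This gives (B1)--(B4).

\emph{Dimension at least $5$.} By Kervaire \cite[Theorem 1]{Ker69}, there is a smooth homology $n$-sphere $P$ with fundamental group $A$. Let $K$ be the $2$-complex of a finite presentation of $A$. By general position there is an embedding $u:K\to P$ inducing an isomorphism on $\pi_1$. Let $C$ be the interior of a smooth regular neighbourhood of $u(K)$, and $V=P\setminus C$. As the codimension is at least $3$, we have $\pi_1(V)\cong A$, so $H_1(V)=0$. This gives (B1)--(B3). The oriented bundle $u^*TP$ has $w_2=0$, so it is trivial over the $2$-complex $K$. Thus $u$ lifts to $\Fr(C)$, which gives (B4).

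\emph{Dimension $4$.} Let $P$ be any closed oriented $4$-manifold with fundamental group $A$. Condition (B1) follows from Poincar\'e duality. Take $u:K\to P$ inducing an isomorphism on $\pi_1$, with $K$ as above.

We first arrange that $u_*=0$ on $H_2(K)$. The group $H_2(K)$ is a direct summand of the group of cellular $2$-chains, so $u_*$ extends to a homomorphism $\theta:C_2(K)\to H_2(P)$. Since $H_2(A)=0$, Hopf's theorem shows that every class in $H_2(P)$ is spherical. We modify $u$ on each $2$-cell $e$ by adding a sphere in the class $-\theta(e)$. Now $u_*=0$ on $H_2(K)$. Since $H_1(K)=0$, it follows that $u^*=0$ on $H^2(P;R)$ for $R=\ZZ$ and $R=\ZZ/2$.

Next put $u$ in general position. It embeds the $1$-skeleton, and immerses the open $2$-cells in the complement of the $1$-skeleton, with transverse double points. By finger moves, arrange that any two distinct $2$-cells meet. Let $\bar C$ be a thin smooth regular neighbourhood of $u(K)$, with interior $C$, and let $V=P\setminus C$. Then $V$ is connected and $\pi_1(V)\to\pi_1(P)$ is onto, by general position. As $u^*w_2=0$, we get (B4) as before.

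The space $\bar C$ is homotopy equivalent to the wedge of $K$ with some circles. By excision and duality,
\[H_2(P,V)\cong H^2(\bar C)\cong H^2(K)\cong\Hom(H_2(K),\ZZ).\]
This group is free abelian, and is generated by the normal discs of the $2$-cells. The map $H_2(P)\to H_2(P,V)$ corresponds to $u^*$, so it vanishes. The exact sequence of the pair now gives (B2), and shows that $H_1(V)$ is free abelian and generated by the meridians $m_i$ of the $2$-cells. Therefore $H_2(H_1(V))=\Lambda^2H_1(V)$ is generated by the classes $m_i\wedge m_j$ with $i\neq j$.

Near an intersection point of the cells $i$ and $j$, choose coordinates in $\CC^2$ in which they are the two axes. The Clifford torus $\{|z|=|w|=\e\}$ lies in $V$ if $\bar C$ is thin enough. It is null-homologous in $P$, and maps to $\pm m_i\wedge m_j$. This proves (B3).
\end{proof}

\subsection{From three blocks to a sphere}\label{ssec.sphere}

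Fix a block of dimension $n\geq3$, and take three copies $(P_j,V_j,A_j)$, with complements $C_j$. Form the connected sum
\[M=P_1\#P_2\#P_3,\qquad V=V_1\sqcup V_2\sqcup V_3,\]
using balls inside the $C_j$, so that $M\setminus V=C_1\#C_2\#C_3$. We have $H_k(M)=\bigoplus_jH_k(P_j)$ for $0<k<n$.

\begin{prop}\label{prop.sphere}
There is a Weinstein cotangent extension $X$ of $(M,V)$ such that $\dd X$ is diffeomorphic to $S^{2n-1}$.
\end{prop}

\begin{proof}
We attach handles to $D^*M$, always in the part of the boundary which lies over $\Int V$ or has been created by earlier handles. The result is then a cotangent extension. The first two steps carry out Quillen's plus construction.

\emph{First step: the fundamental group.} Let $O_j=S^*M|_{\Int V_j}$. Since $n\geq3$, we have $\pi_1(O_j)=\pi_1(V_j)$. Since $M$ is oriented, $c_1(D^*M)=0$. Choose $r_j$ loops which normally generate the commutator subgroup of $\pi_1(V_j)$. By Lemma \ref{lem.isotropic} we can attach $2$-handles along them in $O_j$, keeping $c_1=0$. Call the result $X_1$.

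The group $\pi_1(V_j)$ surjects onto the perfect group $\pi_1(P_j)$, hence so does its commutator subgroup. Thus $X_1$ is simply connected. We have $H_k(X_1)=H_k(M)$ for $k\geq3$, and an exact sequence
\[0\to H_2(M)\to H_2(X_1)\to\ZZ^{r_1+r_2+r_3}\to0.\]

\emph{Second step: the second homology.} Let $W_j$ be the union of $D^*M|_{\Int V_j}$ with its $r_j$ handles, and let $O_j'=W_j\cap\dd X_1$. Let $E_j\subset H_2(X_1)$ be the image of $H_2(W_j)$. The attaching circles are null-homologous in $V_j$, so by (B2) the group $E_j$ is an extension of $\ZZ^{r_j}$ by $H_2(P_j)$. Hence $H_2(X_1)=E_1\oplus E_2\oplus E_3$, and each $E_j$ is free by (B1).

We claim that every element of $E_j$ is represented by a map $S^2\to O_j'$. Since $\pi_1(W_j)=H_1(V_j)$, Hopf's exact sequence reads
\[\pi_2(W_j)\to H_2(W_j)\to H_2(H_1(V_j))\to0.\]
Let $z\in H_2(W_j)$. By (B3) there is $w\in H_2(V_j)$ which vanishes in $H_2(M)$ and has the same image as $z$ in $H_2(H_1(V_j))$. Then $z-w$ is spherical in $W_j$, and has the same image as $z$ in $E_j$. Moreover, up to homotopy, $W_j$ is obtained from $O_j'$ by attaching cells of dimension at least $n\geq3$. So $\pi_2(O_j')\to\pi_2(W_j)$ is onto, and the claim follows.

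By Lemma \ref{lem.isotropic} we can attach $3$-handles along isotropic spheres in $O_j'$ which represent a basis of $E_j$, for each $j$. The resulting domain $X_2$ is simply connected. By (B1), its reduced homology is $\ZZ$ in degree $n$, generated by $[M]$, and zero in all other degrees. For $n=3$ these handles are critical, which makes no difference to the argument.

\emph{Third step: the intersection form.} The attaching regions used so far are compact, so some fibre of $S^*M$ over $\Int V$ is untouched. Starting from this fibre, plumb nine copies of $D^*S^n$ along the following tree: it has one trivalent vertex and three legs of lengths $1$, $2$ and $6$, and $M$ is the end vertex of the longest leg. Removing $M$ leaves the affine diagram $\tilde E_8$, and removing its neighbour as well leaves $E_8$. The resulting domain $X_3$ is simply connected, and its reduced homology is $\ZZ^{10}$ in degree $n$.

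Suppose that $n$ is even. The self-intersection of an oriented Lagrangian is its Euler characteristic, up to a sign depending only on $n$. Up to an overall sign and a choice of orientations, the intersection matrix therefore has diagonal $(\chi(M),2,\dots,2)$ and entries $-1$ along the edges. Its determinant is
\[\chi(M)\det\tilde E_8-\det E_8=-1.\]
If $n$ is odd, the matrix is skew-symmetric. The tree has exactly one perfect matching, so the Pfaffian is $\pm1$.

In both cases the form is unimodular, so $\dd X_3$ is a homology sphere. It is simply connected, because $X_3$ is obtained from it by attaching handles of index at least $n\geq3$. Thus $\dd X_3$ is a homotopy sphere.

\emph{Last step: the smooth structure.} Homotopy spheres of dimension $2n-1\geq5$ form a finite group under connected sum \cite{KM63}. Joining suitably many further copies of $X_3$ to the first one by $1$-handles, away from $S^*M|_{M\setminus V}$, we obtain a domain $X$ whose boundary is the standard smooth sphere.
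\end{proof}

\section{Symplectic homology and short orbits}\label{sec.floer}

\subsection{Symplectic homology of compact subsets}

Floer homology is taken with coefficients in $\ZZ/2$, without grading, and includes all free homotopy classes. Fix a Liouville domain $X$. We use Hamiltonians $H:S^1\times\hat X\to\mathbb R$ which at infinity are affine functions of $\rho_X$, with a positive slope that is not a period. The action of a loop is
\[\mathcal A_H(x)=\int x^*\lambda-\int H(t,x(t))\,dt.\]
The differential, and the continuation maps for $H\leq H'$, do not increase the action. If $H=h(\rho_X)$, a non-constant $1$-periodic orbit at level $\rho$ corresponds to a Reeb orbit of period $T=h'(\rho)$, and its action is $\rho T-h(\rho)$.

For a compact set $K\subset\hat X$ and $0<\e<a$, set
\[S^{\e,a}(K)=\colim_{H<0\text{ on }K}HF^{(\e,a)}(H).\]
We only use this when $K$ is a Liouville subdomain. The group is then independent of $\e$ once $\e$ is smaller than all periods of $\dd K$, and we denote it by $S^a(K)$. It is the filtered positive symplectic homology of $K$. We set $S(K)=\colim_aS^a(K)$.

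Two properties follow directly from the definition. An inclusion $K'\subset K$ induces a \emph{restriction map} $S^a(K)\to S^a(K')$, functorially and compatibly with increasing $a$. A compactly supported exact symplectomorphism $\psi$ of $\hat X$ preserves the class of Hamiltonians and the actions, so it induces isomorphisms $\psi_*:S^a(K)\to S^a(\psi(K))$ which commute with these maps.

We also need the following known results.

\begin{thm}[Locality, {\cite{Vit99}, \cite[\S5.1]{CO18}}]\label{thm.locality}
For a Liouville subdomain $U\subset\hat X$, the group $S^a(U)$ computed in $\hat X$ is canonically isomorphic to the one computed in $\hat U$. This is compatible with increasing $a$ and with restriction to smaller Liouville subdomains.
\end{thm}

The isomorphism of \cite[Lemma 5.1]{CO18} involves $\lambda$ only through $d\lambda$, the actions of loops, and its restrictions near $U$ and at infinity. So if $\psi$ is as above and preserves $\lambda$ near $U$, then $\psi_*$ corresponds to the map induced by the isomorphism of Liouville domains $U\to\psi(U)$.

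For a disc bundle $U=D^*_gM$, the groups computed in $T^*M$ split as direct sums over the free homotopy classes $\alpha$ of $M$. We indicate the summands by a subscript.

\begin{thm}[Viterbo's theorem, \cite{Vit99,AS06,Web06}]\label{thm.viterbo}
Let $\alpha$ be non-trivial, and suppose that $a$ is not the length of a closed geodesic. Then $S^a(D^*_gM)_\alpha$ is isomorphic to the $\ZZ/2$-homology of the space of loops of length less than $a$ in the class $\alpha$, compatibly with increasing $a$.
\end{thm}

Finally, for two disc bundles $U'\subset U$ in $T^*M$, possibly for different metrics, the restriction $S(U)\to S(U')$ is an isomorphism which preserves the summands. This is the invariance of symplectic homology under attaching a trivial cobordism \cite{Vit99,CO18}.

\subsection{Domains with the same short orbits}

\begin{lem}\label{lem.short}
Let $U\subset X$ be a Liouville subdomain, and let $a>0$ be a period of neither $\dd U$ nor $\dd X$. Assume that some set $\Omega\subset\dd U\cap\dd X$, open in both boundaries, contains all closed Reeb orbits of period less than $a$ of both $\dd U$ and $\dd X$. Then the restriction $S^a(X)\to S^a(U)$ is an isomorphism.
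\end{lem}

\begin{proof}
Fix $\e<a$ smaller than all periods of both boundaries. We construct cofinal Hamiltonians $H\leq H'$, for $X$ and $U$ respectively, which have the same orbits in the window $(\e,a)$.

\emph{The Hamiltonians.} Take a small $\delta<\min(\e,1)$, a number $\nu>a$ which is not a period of $\dd X$, and a number $\mu\geq2\nu$ which is not a period of $\dd U$. Choose $\eta\in(0,\mu)$ such that $\dd U$ has no period in $(\mu-\eta,\mu]$. Let $h\leq k$ be smooth convex functions such that:
\begin{itemize}
\item both equal $-\delta$ on $[0,1]$;
\item they agree until their common derivative reaches $(a+\nu)/2$;
\item on $[1+\delta,\infty)$ they are affine, with slopes $\nu$ and $\mu$.
\end{itemize}
For $\rho\geq1$ we have $h(\rho)\leq\nu(\rho-1)$ and $k(\rho)\geq\mu(\rho-2)-1$. Set $H=h(\rho_X)$. For a large number $R$, let $H'$ be:
\begin{itemize}
\item equal to $k(\rho_U)$ on $\{\rho_U\leq R\}$;
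\item a concave function of $\rho_U$ on $\{R\leq\rho_U\leq R+1\}$, with slope going from $\mu$ to $0$;
\item constant on the rest of $\{\rho_X\leq R+2\}$;
\item a convex function of $\rho_X$ on $\{\rho_X\geq R+2\}$, affine of slope $\nu$ for $\rho_X\geq R+3$.
\end{itemize}
Outside $\{\rho_U\leq R\}$ we have $H'\geq\mu(R-2)-1$.

On $\{\rho_U\leq R\}$ we have $h(\rho_X)\leq h(\rho_U)\leq k(\rho_U)$. On the rest of $\{\rho_X\leq R+3\}$ we have $H\leq\nu(R+2)\leq H'$, provided $R$ is large. Further out the slopes agree. So $H\leq H'$. As $\delta\to0$ and $\nu\to\infty$, the functions $H$ are cofinal for $X$ and the functions $H'$ are cofinal for $U$.

\emph{Their orbits.} The orbits of $H'$ in the concave region have action at most
\[(R+1)(\mu-\eta)-\mu(R-2)+1=3\mu+1-(R+1)\eta.\]
Those further out have action at most $(R+3)\nu-\mu(R-2)+1$. Both bounds are negative for $R$ large.

The remaining constant orbits of $H$ and $H'$ have action $\delta<\e$. The remaining non-constant orbits lie at levels $1<\rho<1+\delta$. By convexity, such an orbit of period $T$ has action in $[T+\delta,(1+\delta)T+\delta]$. For $\delta$ small, this action lies in $(\e,a)$ if $T<a$, and is greater than $a$ otherwise.

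The orbits with $T<a$ lie over $\Omega$, where $\rho_X=\rho_U$, and at levels near which $h=k$. Thus $H$ and $H'$ have the same orbits in the window, and $H=H'$ on a neighbourhood of these orbits. These properties, and the inequality $H\leq H'$, persist when we add the same small generic function to both Hamiltonians. We may therefore assume that all orbits are non-degenerate.

\emph{The continuation map.} Use a monotone linear homotopy from $H$ to $H'$, and regular almost complex structures which do not vary along the homotopy near the common orbits. A continuation cylinder $v$ from $x$ to $y$ satisfies
\[E(v)\leq\mathcal A_H(x)-\mathcal A_{H'}(y),\]
and the two actions agree on the common orbits. So either $y$ has strictly smaller action than $x$, or $E(v)=0$ and $v$ is the constant cylinder at $x=y$. This constant cylinder is a solution. It is regular, since the data near it are translation invariant and $x$ is non-degenerate. Hence the continuation map is triangular with ones on the diagonal, so it is an isomorphism of complexes in the window $(\e,a)$. Passing to the colimit gives the result.
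\end{proof}

\section{Rigidity with fixed boundary}\label{sec.rigidity}

We now prove Theorem \ref{M.rigidity}. We may assume that $\alpha$ is non-trivial. As $\dim M\geq3$, we can represent it by an embedded loop $\gamma\subset C=M\setminus V$.

\subsection{Shrinking a loop}

Choose closed tubular neighbourhoods $N\subset\Int N'\subset N'\subset C$ of $\gamma$. Take $a>0$ smaller than:
\begin{itemize}
\item the $g$-distance from $N$ to $M\setminus N'$;
\item the length of every non-constant closed $g$-geodesic;
\item every period of $\dd X$.
\end{itemize}
Let $g'$ be a metric, equal to $g$ outside $\Int N$, for which $\gamma$ has length less than $a$. Let $X'$ be the corresponding cotangent extension from Section \ref{ssec.extension}, and set $U=D^*_{g'}M$. Decreasing $a$ slightly, we may assume that it is a period of neither $\dd X'$ nor $\dd U$. From now on, Floer homology in $\hat X$ is defined using the radial function of $X'$.

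\begin{lem}\label{lem.shrink}
\begin{enumerate}
\item Every loop in $M$ of $g'$-length less than $a$ lies in a class $\alpha^k$ with $k\in\ZZ$.
\item The restriction $S^a(X')\to S^a(U)$ is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
A path of $g'$-length less than $a$ which meets $N$ stays in $N'$, because $g'=g$ outside $N$. A loop of this kind is therefore homotopic to an iterate of $\gamma$. A loop of $g'$-length less than $a$ which misses $N$ has $g$-length less than $a$. It is contractible, since every non-trivial class contains a length-minimising closed geodesic. This proves the first point.

Now consider a closed Reeb orbit of period less than $a$ on $\dd X'$ or on $\dd U$. If it avoided $T^*M|_N$, it would be an orbit of $\dd X$ or of $S^*_gM$, contrary to the choice of $a$. So it meets $T^*M|_N$. Over $C$ the Reeb flow is the unit speed geodesic flow of $g'$, hence the orbit stays over $N'$. Lemma \ref{lem.short} now applies with $\Omega=S^*_{g'}M|_C$.
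\end{proof}

\subsection{The classes seen from the filling}

Let $\Sigma$ be the set of non-trivial free homotopy classes $\beta$ of $M$ for which the composition
\[S^a(X')\to S^a(U)\to S(U)\to S(U)_\beta\]
is non-zero. Here the splitting of $S(U)$ comes from Theorem \ref{thm.locality}. It exists even if $X'$ is simply connected.

By Lemma \ref{lem.shrink} the first map is an isomorphism. By Theorem \ref{thm.viterbo}, the set $\Sigma$ therefore consists of the non-trivial classes which contain a loop of $g'$-length less than $a$. Indeed, such a loop gives a point class which survives in $S(U)_\beta$, and if there is no such loop then $S^a(U)_\beta=0$. Consequently
\begin{equation}\label{eq.sigma}
\alpha\in\Sigma\subset\{\alpha^k:k\in\ZZ\}.
\end{equation}
Moreover $\Sigma$ does not change if, in its definition, we replace $U$ by any disc bundle $U'\subset U$. This is because $S(U)\to S(U')$ is an isomorphism preserving the summands.

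\subsection{Proof of the invariance}

Assume that $c_f$ is pseudo-isotopic to the identity. This condition only involves the symplectisation, which is the same for $X$ and $X'$. Lemma \ref{lem.compact} gives an exact symplectomorphism $\psi$, supported in $\Int X'$, which equals $f^\sharp$ near the zero section $M$.

Choose a disc bundle $U_1\subset U$ so small that $\psi=f^\sharp$ near $U_1$, and that $U_2=f^\sharp(U_1)$ is contained in $U$. The set $U_2$ is again a disc bundle. Since $\psi(X')=X'$, we have a commutative diagram
\[
\begin{array}{ccc}
S^a(X')&\longrightarrow&S(U_1)\\[2pt]
\big\downarrow{\scriptstyle\psi_*}&&\big\downarrow{\scriptstyle\psi_*}\\[2pt]
S^a(X')&\longrightarrow&S(U_2)
\end{array}
\]
whose vertical maps are isomorphisms. By Theorem \ref{thm.locality} and the comment following it, the right-hand map is induced by $f^\sharp$. It therefore sends $S(U_1)_\beta$ onto $S(U_2)_{f_*\beta}$. Hence $f_*\Sigma=\Sigma$, and \eqref{eq.sigma} gives $f_*\alpha=\alpha^k$ for some $k$. This proves Theorem \ref{M.rigidity}.\qed

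\section{Groups of contact mapping classes}\label{sec.groups}

\subsection{Braids with one strand}

Let $(M,V)$ be built from three copies of a block as in Section \ref{ssec.sphere}, and set
\[M'=P_1\#P_2,\qquad C'=C_1\#C_2,\qquad \Gamma=A_1*A_2\subset\pi_1(M').\]
Fix an orientation-preserving embedding $\iota$ of the closed ball of radius $2$ in $C'$, and use the ball of radius $1$ to form $M=M'\#P_3$.

The map $f\mapsto f\circ\iota$ is a fibration from $\Diff_c(C')$ to the space of embeddings of the ball in $C'$. The orientation-preserving embeddings form a space homotopy equivalent to $\Fr(C')$. The fibre consists of the diffeomorphisms fixing the ball pointwise, and these extend by the identity over the summand $P_3$. The connecting map therefore gives a homomorphism
\[\pi_1(\Fr(C'))\to\pi_0\Diff_c(M\setminus V).\]
Concretely, a loop in $\Fr(C')$ is a framed braid with one strand, and we drag $P_3$ along it. By (B4), the inclusion of $\Gamma$ in $\pi_1(M')$ lifts to $\pi_1(\Fr(C'))$. We obtain a homomorphism
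\[\Gamma\to\pi_0\Diff_c(M\setminus V),\qquad h\mapsto[f_h].\]

Take a base point in the image of $\iota$, on the neck, so that $\pi_1(M)=\pi_1(M')*\pi_1(P_3)$. The map $f_h$ is the identity on the summand $P_3$. On $M'$ it is isotopic to the identity, through an isotopy which moves the base point along $h$. With the appropriate convention for composing loops, it thus acts by
\begin{equation}\label{eq.push}
x\mapsto hxh^{-1}\quad\text{on }\pi_1(M'),\qquad\qquad y\mapsto y\quad\text{on }\pi_1(P_3).
\end{equation}

\begin{prop}\label{prop.injective}
Let $X$ be any cotangent extension of $(M,V)$, and let $h\in\Gamma$. If $c_{f_h}$ is pseudo-isotopic to the identity, then $h=1$. In particular, $h\mapsto[c_{f_h}]$ embeds $\Gamma$ in $\pi_0\Cont(\dd X)$.
\end{prop}

\begin{proof}
Let $i\in\{1,2\}$, and choose non-trivial elements $x\in A_i$ and $y\in A_3$. By (B4), the conjugacy class of $xy$ has a representative in $M\setminus V$. By Theorem \ref{M.rigidity} and \eqref{eq.push}, the element $(hxh^{-1})y$ is conjugate to $(xy)^k$ for some $k\in\ZZ$.

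In the free product $\pi_1(M')*\pi_1(P_3)$, these elements have cyclically reduced lengths $2$ and $2|k|$. The conjugacy theorem for free products \cite[Theorem IV.1.4]{LS77} gives $k=\pm1$ and $hxh^{-1}=x^{\pm1}$. So $hA_ih^{-1}$ meets $A_i$ non-trivially. Free factors are malnormal in $\Gamma=A_1*A_2$, hence $h\in A_i$. This holds for both values of $i$, so $h=1$.
\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorems \ref{M.universal} and \ref{M.five}]
By Higman \cite{Hig61}, some finitely presented group contains all finitely presented groups. By Baumslag, Dyer and Miller \cite{BDM83}, it embeds in a finitely presented acyclic group $A$. If $n\geq4$, take a block with this group $A$. If $n=3$, take a block with $A=\ZZ$. Both exist by Proposition \ref{prop.blocks}.

Let $X$ be given by Proposition \ref{prop.sphere}, and let $\xi$ be the Stein fillable contact structure on $\dd X\cong S^{2n-1}$. By Proposition \ref{prop.injective}, the group $\Gamma=A*A$ embeds in $\pi_0\Cont(S^{2n-1},\xi)$.

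It remains to check formal triviality. The closure of $S^*M|_{M\setminus V}$ is not the whole sphere, so it lies in the interior of a smooth closed ball $D$. All the contactomorphisms $c_f$, and all isotopies coming from $\Diff_c(M\setminus V)$, are supported in $D$. So $\Gamma$ maps to the solvable group of Lemma \ref{lem.formal}, and the kernel consists of formally trivial classes.

For $n\geq4$ the group $\Gamma$ is perfect, so the kernel is all of $\Gamma$. For $n=3$ the group $\Gamma$ is free of rank two. The kernel contains a term of its derived series, and hence a free group of rank two.

Finally, let $Y$ be a closed connected manifold of dimension $2n-1$ bounding a Liouville domain $W$. Join $W$ to $X$ by a $1$-handle attached outside $D$. The result is again a cotangent extension of $(M,V)$, it is Weinstein if $W$ is, and its boundary is $Y\#S^{2n-1}\cong Y$. The same argument applies to it.
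\end{proof}

\begin{proof}[Proof of Corollary \ref{M.cor}]
Finite groups are finitely presented. There are finitely presented groups which are not residually finite, and others with unsolvable word problem \cite{LS77}. This gives the first two points. For the third, $(\ZZ/3)^{n+1}$ has no faithful action on $S^{2n-1}$, by Smith's theorem \cite{Smi44}.

For the last point, let $\Xi$ be the space of contact structures. Gray's theorem gives an exact sequence
\[\pi_1\Diff(S^{2n-1})\to\pi_1(\Xi,\xi)\to\pi_0\Cont(S^{2n-1},\xi)\to\pi_0\Diff(S^{2n-1}).\]
The first map is induced by an orbit map, so its image is central. The preimage of $\Gamma$ in $\pi_1(\Xi,\xi)$ is therefore a central extension of $\Gamma$. It splits, because $H_1(\Gamma)=H_2(\Gamma)=0$.
\end{proof}

\subsection{The converse}

Higman's theorem \cite{Hig61} states that every finitely generated, recursively presented group embeds in a finitely presented one. Together with Theorem \ref{M.universal}, this proves one direction of Theorem \ref{M.classification}. The other direction is the following.

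\begin{prop}
For any contact structure $\xi$ on a sphere $S^m$, every finitely generated subgroup of $\pi_0\Cont(S^m,\xi)$ is recursively presented.
\end{prop}

\begin{proof}
We view $S^m$ as the unit sphere in $\mathbb R^{m+1}$. By Gray's theorem we may assume that $\xi=\ker\theta$, where $\theta$ is the restriction of a polynomial $1$-form with rational coefficients.

A \emph{marked diffeomorphism} is a pair $(f,\beta)$, where $f$ is a diffeomorphism and $(\beta_t)_{t\in[0,1]}$ is a continuous path of contact forms from $\theta$ to $f^*\theta$. We define the product of $(f,\beta)$ and $(f',\beta')$ to be $f\circ f'$, marked by $\beta'$ followed by $f'^*\beta$. A contactomorphism $c$ is marked by the straight path from $\theta$ to $c^*\theta$. By Gray's theorem with parameters, this identifies $\pi_0\Cont(S^m,\xi)$ with the group of homotopy classes of marked diffeomorphisms.

Call $(f,\beta)$ \emph{elementary} if:
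\begin{itemize}
\item $f=Q/|Q|$, for a polynomial map $Q$ with rational coefficients;
\item $\beta$ is piecewise linear with rational break times, and all its vertices except the last are polynomial forms with rational coefficients.
\end{itemize}
Elementary pairs are dense, by Weierstrass approximation. Choose elementary representatives for the generators of the subgroup and for their inverses. Multiplying them, we compute from any word a marked diffeomorphism which represents it and is semi-algebraic over $\QQ$.

Say that $(f_0,\beta^0)$ and $(f_1,\beta^1)$ are \emph{adjacent} if the following holds for all $s,t\in[0,1]$. The map $(1-s)f_0+sf_1$ vanishes nowhere, its radial projection $f_s$ to the sphere is a diffeomorphism, and
\[(1-s)\beta^0_t+s\beta^1_t+t\big(f_s^*\theta-(1-s)f_0^*\theta-sf_1^*\theta\big)\]
is a contact form. This formula is then a homotopy between the two pairs.

Being a diffeomorphism and being a contact form are open conditions. So each marked diffeomorphism has a neighbourhood in which any two pairs are adjacent. Cover a homotopy by finitely many such neighbourhoods, and pick elementary pairs in the successive overlaps. We conclude that a word is trivial if and only if its marked diffeomorphism is joined to $(\mathrm{id},\theta)$ by a finite chain of adjacent pairs whose intermediate terms are elementary.

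For semi-algebraic data, being a marked diffeomorphism and being adjacent are first-order statements about the real numbers. They are decidable by Tarski's theorem \cite{Tar51}. Running through all words and all finite chains, we can therefore list the trivial words.
\end{proof}

\end{document}
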